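\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert_\infty}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\widim}{\mathrm{Widim}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Free}{\mathrm{Free}}

\title{Finite-to-one maps, prime powers and mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
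A factor map with at most $k$ points in each fiber preserves topological entropy and changes topological dimension by at most $k-1$. We determine what it can do to mean dimension. Let $q(k)$ be the largest prime power not exceeding $k$. For every such map $\pi:(X,T)\to(Y,S)$ we prove
$\mdim(X,T)\le \mdim(Y,S)\le q(k)\,\mdim(X,T)$.
Every pair of positive real numbers allowed by these inequalities is realized by minimal systems. Thus a two-to-one map can double mean dimension, while a six-to-one map can multiply it by five and no more. The examples come from the Borsuk--Ulam theorem. The upper bound comes from the failure of that theorem outside prime powers, together with a descent theorem for mean dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{section: introduction}

\subsection{Maps with small fibers}

If a map between dynamical systems has small fibers, its domain and its target should have about the same size. For topological entropy this principle is a theorem of Bowen. The aim of this paper is to find its exact form for mean dimension, when the fibers have bounded cardinality.

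We begin with the definitions. By a \textbf{dynamical system} $(X,T)$ we mean a homeomorphism $T$ of a compact metrizable space $X$. It is \textbf{minimal} if all orbits are dense. A \textbf{factor map} $\pi:(X,T)\to(Y,S)$ is a continuous surjection with $\pi\circ T=S\circ\pi$. We call it \textbf{at most $k$-to-one} if no fiber has more than $k$ points.

Let $(Z,d)$ be a compact metric space. A continuous map on $Z$ is an \textbf{$\varepsilon$-embedding} if all its fibers have diameter less than $\varepsilon$. We write $\widim_\varepsilon(Z,d)$ for the least dimension of a finite simplicial complex that receives an $\varepsilon$-embedding from $Z$, and we give the empty set the value $0$. For a system $(X,T)$ with a metric $d$, put $d_N(x,x')=\max_{0\le n<N}d(T^nx,T^nx')$. Gromov's \textbf{mean dimension} \cite{Gromov99,LW} is the topological invariant
\[ \mdim(X,T)=\lim_{\varepsilon\to0}\left(\lim_{N\to\infty}\frac{\widim_\varepsilon(X,d_N)}{N}\right). \]

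For a factor map $\pi:(X,T)\to(Y,S)$, Bowen \cite[Theorem 17]{Bowen} proved
\begin{equation}\label{eq: Bowen}
 \htop(Y,S)\le\htop(X,T)\le\htop(Y,S)+\sup_{y\in Y}\htop(\pi^{-1}(y),T).
\end{equation}
Shi and Tsukamoto \cite{ST} looked for a counterpart of \eqref{eq: Bowen} for systems of positive mean dimension. With the waist inequality they showed, for full shifts and for certain minimal subshifts, that a map which lowers mean dimension has fibers of infinite entropy. They asked whether this is always so. After a further step by Tsukamoto \cite{T2}, Huo, Ouyang, Shi and Tsukamoto \cite{HOST} answered the question by proving
\begin{equation}\label{eq: HOST}
 \mdim(X,T)\le\mdim(Y,S)+\underline{\mathrm{mdim}}_{\mathrm M}(\pi,T,d).
\end{equation}
The last term is the lower conditional metric mean dimension. It vanishes when the entropy of the fibers is bounded.

This gives the counterpart of the right half of \eqref{eq: Bowen}. The left half has no counterpart for general maps, since every system is a factor of a zero-dimensional one. So one of the best known consequences of \eqref{eq: Bowen}, the invariance of entropy under finite-to-one factor maps, is left open for mean dimension.

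\subsection{Maps that raise mean dimension}

It turns out that invariance fails, and that the extent of the failure depends on the arithmetic of $k$. Let $q(k)$ be the largest prime power not exceeding $k$, with $q(1)=1$. For example, $q(5)=q(6)=5$ and $q(13)=q(14)=q(15)=13$.

\begin{theorem}\label{theorem: inequality}
If $\pi:(X,T)\to(Y,S)$ is an at most $k$-to-one factor map, then
\[ \mdim(X,T)\le\mdim(Y,S)\le q(k)\cdot\mdim(X,T). \]
\end{theorem}

The first inequality is elementary, and it is also a special case of \eqref{eq: HOST}. The second one with $k$ in place of $q(k)$ is not hard either. The content of the theorem is the constant $q(k)$. The next theorem shows that there is no further restriction.

\begin{theorem}\label{theorem: realization}
Let $k$ be a natural number, and let $s,t$ be real numbers with $0<s\le t\le q(k)s$. There is an at most $k$-to-one factor map $\pi:(X,T)\to(Y,S)$ between minimal systems such that
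\[ \mdim(X,T)=s,\qquad \mdim(Y,S)=t. \]
\end{theorem}

Taking $k=2$, we get a minimal system of mean dimension one with an at most two-to-one factor of mean dimension two. The fibers carry no entropy at all, so \eqref{eq: HOST} can be strict by any amount even for such maps. Similarly, an at most three-to-one map can triple mean dimension. But the two phenomena cannot be composed: by Theorem \ref{theorem: inequality}, the composite would multiply mean dimension by at most five.

The growth of mean dimension is caused by branching. Without branching, the expected statement is true.

\begin{theorem}\label{theorem: covering}
If a factor map $\pi:(X,T)\to(Y,S)$ is a local homeomorphism, then $\mdim(X,T)=\mdim(Y,S)$.
\end{theorem}

Theorems \ref{theorem: inequality} and \ref{theorem: covering} both follow from a descent theorem for maps with totally disconnected fibers (Theorem \ref{theorem: technical}).

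\subsection{On an analogue of the second Hurewicz theorem}

Hurewicz proved two theorems on maps $f:X\to Y$ between compact metrizable spaces; see \cite[\S1.12]{Engelking}. The first is
\begin{equation}\label{eq: Hurewicz one}
 \dim X\le\dim Y+\sup_{y\in Y}\dim f^{-1}(y).
\end{equation}
Its direct analogue for mean dimension is false \cite{T1}, and \eqref{eq: HOST} is a correct replacement. The second says that an at most $k$-to-one surjection satisfies
\begin{equation}\label{eq: Hurewicz two}
 \dim Y\le\dim X+k-1.
\end{equation}
An additive constant disappears when we average over time. So \eqref{eq: Hurewicz two}, like \eqref{eq: Bowen}, predicts that mean dimension is invariant. The history in coarse geometry points the same way: Miyata and Virk \cite{MV} first obtained a multiplicative bound for asymptotic dimension, and Austin and Virk \cite{AV} later improved it to an additive one. Theorems \ref{theorem: inequality} and \ref{theorem: realization} say that for mean dimension the true bound is multiplicative, and they give its constant. We have not found the question treated in the literature. Levin \cite{Levin} studies a different problem, the existence of finite-to-one maps into cubical shifts.

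Several ingredients of the proofs are borrowed. The restriction to prime powers enters through a theorem of Avvakumov, Karasev and Skopenkov \cite{AKS}, proved for the topological Tverberg problem. The block construction of minimal systems is that of Lindenstrauss and Weiss \cite{LW}, which is also used in \cite{ST}. At each stage of it we delete a set at a bounded cost in the Borsuk--Ulam theorem. This is a form of the constraint method of Gromov \cite{Gromov10} and of Blagojevi\'c, Frick and Ziegler \cite{BFZ}. The deleted sets are defined by staggered grids, as in the work of Kolmogorov and Ostrand \cite{Ostrand}. The Borsuk--Ulam theorem was used earlier to obstruct embeddings of dynamical systems by Dranishnikov and Levin \cite{DL}.

\begin{remark}
A uniform bound on the fibers is needed. Apply Theorem \ref{theorem: realization} with $(s,t)=(1,q)$ for every prime power $q$, and take the one-point compactifications of the disjoint unions. At any given scale, all but finitely many components are negligible. So we obtain a factor map with finite fibers from a system of mean dimension one onto a system of infinite mean dimension.
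\end{remark}

Our method does not decide the following case.

\begin{problem}
Can a factor map with finite fibers of unbounded cardinality send a system of mean dimension zero onto one of positive mean dimension?
\end{problem}

\subsection{Organization of the paper}

In \S\ref{section: BU} we recall the two facts of equivariant topology that we need. In \S\ref{section: preliminary} we collect three lemmas on light maps and width dimension. In \S\ref{section: technical} we prove the descent theorem and deduce Theorems \ref{theorem: inequality} and \ref{theorem: covering}. Theorem \ref{theorem: realization} is proved in \S\ref{section: construction}.

\section{The Borsuk--Ulam theorem and prime powers}\label{section: BU}

Let $p$ be a prime, $G=(\mathbb Z/p\mathbb Z)^e$ with $e\ge1$, and $q=|G|$. The following form of the Borsuk--Ulam theorem is well known; see Clapp--Puppe \cite{CP}, Bartsch \cite{Bartsch} or Volovikov \cite{Volovikov}.

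\begin{theorem}\label{theorem: BU}
Let $G$ act linearly on the sphere $S^n$, and simplicially on a finite complex $K$ with no point fixed by all of $G$. If there is an equivariant continuous map $S^n\to K$, then $\dim K\ge n$.
\end{theorem}

We recall the reason. If $\dim K<n$, comparing the spectral sequences of the two Borel constructions shows that $H^*(BG;\mathbb F_p)\to H_G^*(K;\mathbb F_p)$ is injective. The localization theorem then gives a fixed point.

Let $\mathcal S$ be the finite set of nonempty proper subsets of $G$. The group acts on it by translation, without a fixed point. An invariant open subset of a $G$-space is called \textbf{elementary} if it has a continuous equivariant map to the discrete space $\mathcal S$. Disjoint unions of elementary sets are elementary, and so are their preimages under equivariant continuous maps.

\begin{corollary}\label{corollary: elementary}
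Let $G$ act by isometries on a metric space $Z$.
\begin{enumerate}
\item If $\varphi:Z\to\mathbb R^G$ is continuous and equivariant, then the set of $z$ for which $\varphi(z)$ is a nonconstant function on $G$ is a union of $q-1$ elementary sets.
\item If $C\subset Z$ is closed and invariant, then every elementary subset of the space $C$ is contained in an elementary subset of $Z$.
\item If $Z$ is the unit sphere of an $n$-dimensional normed representation of $G$, then $Z$ is not covered by fewer than $n$ elementary sets.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) For $1\le i<q$, consider the set where the $i$-th largest entry of $\varphi(z)$ is strictly larger than the next one. Map it to $\mathcal S$ by the positions of the $i$ largest entries.

(2) Write the given set as the disjoint union of the fibers $U_E$ $(E\in\mathcal S)$ of its map to $\mathcal S$. The sets $\{z:\dist(z,U_E)<\dist(z,C\setminus U_E)\}$, where $\dist(z,\emptyset)=\infty$, are open and pairwise disjoint. They contain the sets $U_E$ and are permuted by $G$ in the same way.

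(3) A cover by $m$ elementary sets and an invariant partition of unity give an equivariant map to the join of $m$ copies of $\mathcal S$. This complex has dimension $m-1$ and no fixed point. So $m\ge n$ by Theorem \ref{theorem: BU}.
\end{proof}

Outside prime powers the situation is the opposite. Let $\Sigma_j$ be the symmetric group. The next theorem strengthens a result of \"Ozaydin. Its important feature is that $K$ may have any dimension.

\begin{theorem}[Avvakumov--Karasev--Skopenkov \cite{AKS}]\label{theorem: AKS}
Suppose $j\ge2$ is not a prime power. Every finite complex $K$ with a free simplicial action of $\Sigma_j$ admits an equivariant continuous map
\[ K\to(\mathbb R^2)^j\setminus\{(v,\dots,v)\mid v\in\mathbb R^2\}, \]
where $\Sigma_j$ permutes the $j$ factors.
\end{theorem}

A covering space is of \textbf{finite type} if it is trivial over each member of some finite open cover of the base.

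\begin{corollary}\label{corollary: subcovering}
For every $j\ge1$ there is a number $r_j$ with the following property. Let $E\to B$ be a $j$-sheeted covering of finite type over a metrizable space. Then $B$ is covered by $r_j$ open sets, over each of which $E$ contains a subcovering with at least one and at most $q(j)$ sheets.
\end{corollary}

\begin{proof}
We use induction on $j$. If $j$ is $1$ or a prime power, take $r_j=1$. Otherwise consider the principal $\Sigma_j$-bundle of orderings of the fibers. As it is of finite type, it maps equivariantly to a finite join of copies of $\Sigma_j$. By Theorem \ref{theorem: AKS} we get a continuous map $(\chi_1,\chi_2):E\to\mathbb R^2$ that is nonconstant on every fiber.

For $c\in\{1,2\}$ and $1\le i<j$, consider the set of points of $B$ over which the $i$-th largest value of $\chi_c$ is strictly larger than the next one. These open sets cover $B$. Over each of them the $i$ highest points form an $i$-sheeted subcovering of finite type. Since $q(i)\le q(j)$, we can take $r_j=2\sum_{i<j}r_i$.
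\end{proof}

\section{A preliminary on light maps}\label{section: preliminary}

A continuous map is \textbf{light} if all its fibers are totally disconnected. Let $f:Z\to P$ be a continuous map of compact metrizable spaces. By the monotone--light factorization \cite{Whyburn}, the connected components of the fibers of $f$ form a compact metrizable quotient $P'$ of $Z$, and the induced map $P'\to P$ is light. Hence, by \eqref{eq: Hurewicz one},
\begin{equation}\label{eq: monotone}
 \dim P'\le\dim P.
\end{equation}
We also use the standard fact that $\widim_\varepsilon(Z,d)\le n$ whenever $Z$ has an $\varepsilon$-embedding into a compact metrizable space of dimension $n$. The letter $d$ denotes the metric of whichever space is under discussion.

\begin{lemma}\label{lemma: chain}
Let $\rho:W\to Y$ be a light map of compact metric spaces. For every $a>0$ there is $b>0$ with the following property. If $w_0,\dots,w_m\in W$ satisfy $d(w_i,w_{i+1})<b$ for all $i$, and the set $\{\rho(w_0),\dots,\rho(w_m)\}$ has diameter less than $3b$, then $d(w_0,w_m)<a$.
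\end{lemma}

\begin{proof}
Otherwise take a counterexample for each $b=1/n$. A Hausdorff limit of these finite sets is connected, lies in one fiber, and has diameter at least $a$.
\end{proof}

\begin{lemma}\label{lemma: light}
If $\rho:(W,T)\to(Y,S)$ is a light equivariant map, then $\mdim(W,T)\le\mdim(Y,S)$.
\end{lemma}

\begin{proof}
Take $a,b$ as in Lemma \ref{lemma: chain}, and let $f:(Y,d_N)\to P$ be a $b$-embedding. Let $Q$ be a component of a fiber of $f\circ\rho$. For $0\le n<N$ the set $T^nQ$ is connected and its image has diameter less than $b$. So $Q$ has $d_N$-diameter at most $a$. By \eqref{eq: monotone} we get $\widim_{2a}(W,d_N)\le\widim_b(Y,d_N)$.
\end{proof}

For $u\in[0,1]^D$, let $\rk(u)$ be the number of coordinates of $u$ in the open interval $(0,1)$. We write $u'\prec u$ if $u'_i=u_i$ whenever $u_i\in\{0,1\}$. This relation is transitive, and it implies $\rk(u')\le\rk(u)$. For maps into the cube it is understood pointwise. The next lemma is the familiar procedure of pushing a map into a skeleton; compare \cite[\S4]{LW}.

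\begin{lemma}\label{lemma: cube}
Let $B$ be a closed subset of a compact metrizable space $Z$, and let $H:Z\to[0,1]^D$ be continuous. Let $f:B\to P$ be a continuous map to a compact metrizable space of dimension at most $n$. Suppose that $\norm{H(z)-H(z')}<1$ whenever $z,z'$ lie in the same component of a fiber of $f$. Then there is a continuous $H':Z\to[0,1]^D$ with $H'\prec H$ on $Z$ and $\rk\, H'\le n$ on $B$.
\end{lemma}

\begin{proof}
By \eqref{eq: monotone} we may assume that the fibers of $f$ are connected. For each $i$, the compact sets $P_i^0=f(B\cap\{H_i=0\})$ and $P_i^1=f(B\cap\{H_i=1\})$ are then disjoint. Choose a finite open cover of $P$ of multiplicity at most $n+1$, no member of which meets both $P_i^0$ and $P_i^1$ for any $i$. Assign to each member the vertex of the cube whose $i$-th coordinate is $1$ if the member meets $P_i^1$, and $0$ otherwise. A partition of unity now gives a map $H'\prec H$ on $B$. Its image lies in a finite union of convex polytopes of dimension at most $n$.

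For $m=D,D-1,\dots,n+1$ in turn, choose in each $m$-dimensional face of the cube an interior point outside these polytopes, and project the face radially from that point onto its boundary. Each step preserves the relation $H'\prec H$, and the image stays in a finite union of polytopes of dimension at most $n$. At the end $\rk\, H'\le n$ on $B$.

Finally set $H'_i=H_i$ on the closed set $\{H_i=0\}\cup\{H_i=1\}$, which is consistent with its values on $B$, and extend $H'_i$ to $Z$ by Tietze's theorem.
\end{proof}

\section{Main technical theorem}\label{section: technical}

\subsection{Descent of mean dimension}

Let $\rho:W\to Y$ be a continuous map of compact metric spaces, and let $U\subset Y$ be open. A \textbf{$\delta$-section} over $U$ is a map $\xi:U\to W$, not necessarily continuous, such that
\begin{itemize}
\item $d(\rho(\xi(y)),y)<\delta$ for every $y\in U$;
\item every point of $U$ has a neighborhood whose image under $\xi$ has diameter less than $\delta$.
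\end{itemize}

\begin{theorem}[Main technical theorem]\label{theorem: technical}
Let $\rho:(W,T)\to(Y,S)$ be a light equivariant map. Suppose there is a number $r$ such that, for every $\delta>0$, the space $Y$ is covered by $r$ open sets that admit $\delta$-sections. Then
\[ \mdim(Y,S)=\mdim(W,T). \]
\end{theorem}

The open sets may depend on $\delta$, and they need not be related to the dynamics. We will handle them one at a time. Each of them costs one change of scale and one extra dimension. The point of the next proposition is that the new scale $\varepsilon'$ does not depend on $N$.

\begin{proposition}\label{prop: step}
Let $\rho:(W,T)\to(Y,S)$ be a light equivariant map, and let $s>\mdim(W,T)$. For every $\varepsilon>0$ there are $\varepsilon'>0$ and a natural number $L$ such that, for each multiple $N$ of $L$, some $\delta>0$ has the following property. If $A,B\subset Y$ are closed and an open neighborhood of $A$ admits a $\delta$-section, then
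\[ \widim_\varepsilon(A\cup B,d_N)\le\max\left\{sN,\ \widim_{\varepsilon'}(B,d_N)+1\right\}. \]
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the constants.}
Choose a continuous map $F:Y\to[0,1]^\ell$ such that, whenever $d(y,y')\ge\varepsilon/2$, some coordinate of $F$ is $0$ at $y$ and $1$ at $y'$. Put $F_N=(F,F\circ S,\dots,F\circ S^{N-1})$. Any continuous map $H'\prec F_N$ is an $\varepsilon$-embedding for $d_N$. The points of rank at most $n$ form the $n$-skeleton of the cube. So it is enough to find $H'\prec F_N$ whose rank on $A\cup B$ satisfies the stated bound.

Let $\tau:[0,1]\to[0,1]$ be $0$ on $[0,\frac14]$, be $1$ on $[\frac34,1]$, and have slope $2$ in between. We apply $\tau$ to vectors coordinatewise. Choose $\varepsilon_1>0$ so that $\tau\circ F\circ\rho$ varies by less than $1$ on sets of diameter less than $\varepsilon_1$. Then choose $L$ with $\widim_{\varepsilon_1}(W,d_L)\le sL$. Lemma \ref{lemma: cube} gives a continuous map $g:W\to[0,1]^{\ell L}$ with $g\prec\tau\circ F_L\circ\rho$ and $\rk\, g\le sL$. For a multiple $N$ of $L$ put $g_N=(g,g\circ T^L,\dots,g\circ T^{N-L})$. Then
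\begin{equation}\label{eq: gN}
 g_N\prec\tau\circ F_N\circ\rho,\qquad \rk\, g_N\le sN.
\end{equation}

By Lemma \ref{lemma: chain} and uniform continuity, there is $\varepsilon'>0$ with two properties:
\begin{enumerate}
\item[(a)] $F$ varies by less than $1$ on sets of diameter less than $\varepsilon'$;
\item[(b)] if $d(w_i,w_{i+1})<\varepsilon'$ for all $i$, and $\{\rho(w_0),\dots,\rho(w_m)\}$ has diameter less than $3\varepsilon'$, then $\norm{g(w_0)-g(w_m)}<\frac14$.
\end{enumerate}
Given $N$, choose $\delta>0$ so small that two points of $W$, or of $Y$, at distance less than $\delta$ have $d_N$-distance less than $\varepsilon'$, and their images under $g_N$, or under $F_N$, differ by less than $\frac1{16}$.

\emph{Step 2: lowering the rank on $A$.}
Let $\xi$ be a $\delta$-section over an open set $U\supset A$. A partition of unity on $U$ gives a continuous map $\tilde g:U\to[0,1]^{\ell N}$ with $\norm{\tilde g-g_N\circ\xi}\le\frac1{16}$. Put $\Gamma=\tau\circ\tilde g$. For $y\in U$, \eqref{eq: gN} and the choice of $\delta$ give
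\[ \Gamma(y)\prec g_N(\xi(y))\prec\tau\big(F_N(\rho(\xi(y)))\big)\prec F_N(y). \]
In particular $\rk\,\Gamma\le sN$. Take a continuous $\varphi:Y\to[0,1]$ which equals $1$ on $A$ and has support in $U$. Define
\[ H=\varphi\,\Gamma+(1-\varphi)F_N:Y\to[0,1]^{\ell N}. \]
Then $H\prec F_N$, and $\rk\, H\le sN$ on $A$.

\emph{Step 3: lowering the rank on $B$.}
We may assume $B\neq\emptyset$. Let $f:(B,d_N)\to P$ be an $\varepsilon'$-embedding with $\dim P=\widim_{\varepsilon'}(B,d_N)$. Let $Q$ be a component of a fiber of $(f,\varphi):B\to P\times[0,1]$, and let $y,y'\in Q$. We claim that $\norm{H(y)-H(y')}<1$.

The function $\varphi$ is constant on $Q$, and $\norm{F_N(y)-F_N(y')}<1$ by (a). So it suffices to prove $\norm{\Gamma(y)-\Gamma(y')}<1$ when $\varphi>0$ on $Q$. In that case $Q\subset U$. As $Q$ is connected, there are points $y=y_0,y_1,\dots,y_m=y'$ of $Q$ with $d(\xi(y_i),\xi(y_{i+1}))<\delta$.

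Fix $0\le n<N$ and put $w_i=T^n\xi(y_i)$. Consecutive points $w_i$ are at distance less than $\varepsilon'$. Each $\rho(w_i)$ is at distance less than $\varepsilon'$ from $S^ny_i$, and $S^nQ$ has diameter less than $\varepsilon'$. So (b) applies. Using it for $n=0,L,\dots,N-L$, we get $\norm{g_N(\xi(y))-g_N(\xi(y'))}<\frac14$. Therefore
\[ \norm{\Gamma(y)-\Gamma(y')}\le2\left(\tfrac14+\tfrac1{16}+\tfrac1{16}\right)<1. \]
This proves the claim.

Lemma \ref{lemma: cube} now gives a continuous $H'\prec H$ on $Y$ with $\rk\, H'\le\dim P+1$ on $B$. On $A$ we still have $\rk\, H'\le\rk\, H\le sN$. Since $H'\prec F_N$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: technical}]
One inequality is Lemma \ref{lemma: light}. For the other, we may assume that $\mdim(W,T)$ is finite. Let $s>\mdim(W,T)$ and $\varepsilon_0>0$. For $i=1,\dots,r$ in turn, apply Proposition \ref{prop: step} to $\varepsilon_{i-1}$, and call the resulting constants $\varepsilon_i$ and $L_i$. Let $N$ be a common multiple of the $L_i$, and let $\delta$ be small enough for all $r$ applications.

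Cover $Y$ by open sets $U_1,\dots,U_r$ with $\delta$-sections, and choose closed sets $A_i\subset U_i$ that still cover $Y$. Put $B_i=A_{i+1}\cup\dots\cup A_r$, so that $B_0=Y$ and $B_r=\emptyset$. Then
\[ \widim_{\varepsilon_{i-1}}(B_{i-1},d_N)\le\max\{sN,\ \widim_{\varepsilon_i}(B_i,d_N)+1\}\qquad(1\le i\le r). \]
Hence $\widim_{\varepsilon_0}(Y,d_N)\le sN+r$. Divide by $N$, let $N\to\infty$, and then let $\varepsilon_0\to0$. We get $\mdim(Y,S)\le s$.
\end{proof}

Theorem \ref{theorem: covering} follows at once. A surjective local homeomorphism of compact spaces has finite fibers, and finitely many open sets with continuous sections cover its target.

\subsection{Proof of Theorem \ref{theorem: inequality}}

Let $\pi:(X,T)\to(Y,S)$ be an at most $k$-to-one factor map. Theorem \ref{theorem: realization} will show that $\pi$ itself need not satisfy the hypothesis of Theorem \ref{theorem: technical}. So instead of choosing one point in each fiber, we choose at most $q(k)$ points. Define
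\[ W=\{E\subset X\mid 1\le|E|\le q(k),\ \pi(E)\text{ is a single point}\}. \]
This space is compact in the Hausdorff metric, and $T$ acts on it. The natural map $\rho:W\to Y$ is continuous and equivariant and has finite fibers.

\begin{lemma}\label{lemma: W}
$\mdim(W,T)\le q(k)\,\mdim(X,T)$.
\end{lemma}

\begin{proof}
Let $f:(X,d_N)\to P$ be an $\varepsilon$-embedding into a finite complex. Let $\mathcal F$ be the space of nonempty subsets of $P$ with at most $q(k)$ points. The sets with exactly $j$ points form a subspace locally homeomorphic to $P^j$. So $\mathcal F$ is a countable union of compact sets of dimension at most $q(k)\dim P$, and $\dim\mathcal F\le q(k)\dim P$ by the countable sum theorem. The map $E\mapsto f(E)$ is an $\varepsilon$-embedding of $(W,d_N)$ into $\mathcal F$. Thus $\widim_\varepsilon(W,d_N)\le q(k)\widim_\varepsilon(X,d_N)$.
\end{proof}

\begin{proposition}\label{prop: sections}
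There is a number $r$, depending only on $k$, such that for every $\delta>0$ the space $Y$ is covered by $r$ open sets that admit $\delta$-sections of $\rho$.
\end{proposition}

\begin{proof}
The fibers of $\pi$ need not vary continuously. We first replace them by measures that do, as in Cellina's approximate selection theorem \cite{Cellina}. We then extract covering spaces from these measures and apply Corollary \ref{corollary: subcovering}.

\emph{Step 1: measures.}
Put $\eta=\delta/(2\cdot8^{k^2}+5)$. Each $y\in Y$ has an open neighborhood $O_y$ inside the open $\delta$-ball about $y$, such that $\pi^{-1}(O_y)$ lies in the open $\eta$-neighborhood of $\pi^{-1}(y)$. Take a finite partition of unity $\{\varphi_v\}$ on $Y$ with nonempty supports. Make the supports so small that, for each $y$, all supports containing $y$ lie in a single set $O_{\hat y}$. Fix such a point $\hat y$ for each $y$, and note that $d(y,\hat y)<\delta$.

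Choose $x_v\in\pi^{-1}(\supp\,\varphi_v)$, and define
\[ V(y)=\{x_v\mid y\in\supp\,\varphi_v\},\qquad \mu_y=\sum_v\varphi_v(y)\,\delta_{x_v}, \]
where $\delta_{x}$ is the unit mass at $x$. The probability measure $\mu_y$ is carried by $V(y)$, and its weights are continuous in $y$. For every set $V$, the condition $V(y)\subset V$ is open in $y$. Every point of $V(y)$ is at distance less than $\eta$ from $\pi^{-1}(\hat y)$, a set with at most $k$ points.

\emph{Step 2: clusters.}
Put $\eta_i=8^i\eta$ for $1\le i\le k^2$. Call a finite subset of $X$ \emph{$i$-regular} if no two of its points are at a distance in $[\eta_i,2\eta_i]$. In such a set, being at distance less than $\eta_i$ is an equivalence relation. We call its classes \emph{clusters}.

The intervals $[\eta_i-2\eta,2\eta_i+2\eta]$ are pairwise disjoint and do not contain $0$. At most $\binom k2$ of them contain a distance between two points of $\pi^{-1}(\hat y)$. Hence $V(y)$ is $i$-regular for some $i$. For any such $i$ it has at most $k$ clusters, because $2\eta<\eta_i$. List their $\mu_y$-masses as $m_1\ge m_2\ge\cdots$, padded with zeros. For $1\le j\le k$ let
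\[ U_{i,j}=\{y\in Y\mid V(y)\text{ is $i$-regular and }m_j>m_{j+1}\}. \]
These sets cover $Y$, since $m_1>0=m_{k+1}$.

We claim that $U_{i,j}$ is open, and that the $j$ heaviest clusters form a $j$-sheeted covering of finite type over it. Let $V$ be an $i$-regular subset of $\{x_v\}$, and let $C_1,\dots,C_j$ be distinct clusters of $V$. Consider the set of $y$ such that $V(y)\subset V$ and each $\mu_y(C_a)$ is positive and larger than the mass of every cluster of $V$ other than $C_1,\dots,C_j$. This set is open and is contained in $U_{i,j}$. Over it, the $j$ heaviest clusters are the sets $C_a\cap V(y)$, so we obtain a trivialization. There are finitely many such charts, and they cover $U_{i,j}$. For two charts, $C_a\cap V(y)=C'_b\cap V(y)$ holds exactly when $\mu_y(C_a\cap C'_b)>0$. This is an open condition, so the transition permutations are locally constant. The claim follows.

\emph{Step 3: sections.}
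By Corollary \ref{corollary: subcovering}, $U_{i,j}$ is covered by $r_j$ open sets, over each of which there is a subcovering with at least one and at most $q(k)$ sheets. Let $U$ be one of them. For $y\in U$ the subcovering selects some clusters of $V(y)$. For each selected cluster, pick a point of $\pi^{-1}(\hat y)$ at distance less than $\eta$ from it. Let $\xi(y)\in W$ be the set of picked points. Then $\rho(\xi(y))=\hat y$ is at distance less than $\delta$ from $y$.

If $y'$ is close to $y$, then $V(y')\subset V(y)$, and the clusters selected at $y'$ are the nonempty traces on $V(y')$ of those selected at $y$. So the Hausdorff distance between $\xi(y)$ and $\xi(y')$ is less than $\eta_i+2\eta$. Since $2(\eta_i+2\eta)<\delta$, the map $\xi$ is a $\delta$-section. We can take $r=k^2(r_1+\dots+r_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: inequality}]
The first inequality is Lemma \ref{lemma: light}. Theorem \ref{theorem: technical}, Proposition \ref{prop: sections} and Lemma \ref{lemma: W} give
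\[ \mdim(Y,S)=\mdim(W,T)\le q(k)\,\mdim(X,T).\qedhere \]
\end{proof}

\section{Construction of minimal systems}\label{section: construction}

In this section we prove Theorem \ref{theorem: realization}. We may assume $k\ge2$, because for $k=1$ we can take the identity map of a system $X$ obtained for $k=2$. Put $q=q(k)=p^e$ and $G=(\mathbb Z/p\mathbb Z)^e$.

We may also assume $t<q-1$. Indeed, suppose that $(s/a,t/a)$ is realized by $\pi:(X,T)\to(Y,S)$ for a natural number $a$. Let $X'\subset X$ be a $T^a$-minimal set. Then $X$ is a finite disjoint union of translates of $X'$, so $\mdim(X',T^a)=\mdim(X,T^a)=s$. In the same way $\mdim(\pi(X'),S^a)=t$.

Set
\[ \theta=\frac st\in\left[\frac1q,1\right],\qquad \varrho=\frac t{q-1}\in(0,1). \]
The idea is as follows. We start from a system of mean dimension $t$ with a $G$-symmetry, and delete one set for each scale. The deletions lower the mean dimension to $s$. Each deleted set is a union of only $q-1$ elementary sets per long block. So the Borsuk--Ulam theorem keeps the mean dimension of the quotient at $t$.

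\subsection{The deleted sets}

Our alphabet is
\[ A=\Big\{a\in[0,1]^G\ \Big|\ \min_{h\in G}a(h)=0\Big\}. \]
It is a polyhedron of dimension $q-1$, and $G$ acts on it by permuting the coordinates. Fix a bijection $\iota:G\to\{0,\dots,q-1\}$. For $j\ge1$ and $h\in G$ put
\[ \Theta_{j,h}=\bigcup_{i=1}^{j-1}\left(\frac{qi+\iota(h)}{qj},\ \frac{qi+\iota(h)+1}{qj}\right)\subset\left(\frac1j,1\right). \]
For fixed $j$ these $q$ open sets are pairwise disjoint. Let $I$ be a finite set with $M$ elements. For $c=(c_n)_{n\in I}\in A^I$ define
\[ \nu_j(c)=\#\{(n,h)\in I\times G\mid c_n(h)\in\Theta_{j,h}\}, \]
\[ R_j(I)=\{c\in A^I\mid \nu_j(gc)>\theta(q-1)M\text{ for some }g\in G\}. \]
The set $R_j(I)$ is open and $G$-invariant. We use the max-norm on $A^I$.

\begin{lemma}\label{lemma: deleted}
\begin{enumerate}
\item $R_j(I)$ is a union of $q-1$ elementary sets.
\item $\widim_{2/j}\left(A^I\setminus R_j(I),\norm{\cdot}\right)\le\theta(q-1)M$.
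\item We have $c\notin R_j(I)$ if $\norm{c}\le1/j$, and also if at most $\theta M$ of the letters $c_n$ are nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A point $c$ has at most $(q-1)M$ nonzero coordinates. By the disjointness of the sets $\Theta_{j,h}$, each of them is counted in $\nu_j(gc)$ for at most one $g$. Hence
\[ \sum_{g\in G}\nu_j(gc)\le(q-1)M\le q\cdot\theta(q-1)M. \]
Let $O=\{c\mid\nu_j(c)>\theta(q-1)M\}$. We have shown that no point lies in all the open sets $gO$, whose union is $R_j(I)$. So the function $g\mapsto\dist(c,A^I\setminus gO)$ is nonconstant exactly when $c\in R_j(I)$. Apply Corollary \ref{corollary: elementary} (1).

(2) For $v\in[0,1]$, let $\kappa_h(v)$ be $qj$ times the length of $\Theta_{j,h}\cap[0,v]$. This function is continuous, its fibers have length less than $2/j$, and it takes integer values outside $\Theta_{j,h}$. So $c\mapsto(\kappa_h(c_n(h)))_{n,h}$ is a $(2/j)$-embedding. It sends $c$ into a face of dimension at most $\nu_j(c)$ of the unit cubical grid.

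(3) In the first case $\nu_j(gc)=0$ for all $g$. In the second case $c$ has at most $\theta(q-1)M$ nonzero coordinates.
\end{proof}

\subsection{The systems}

Intervals in this subsection are intervals of integers. Choose rational numbers $\alpha_j\in(0,1)$ with $\prod_{j\ge1}\alpha_j=\varrho$. We construct by induction
\begin{itemize}
\item a natural number $N_j$ and a set $I_j\subset[0,N_j)$, with $M_j=|I_j|$;
\item a word $w_j\in A^{[0,N_j)\setminus I_j}$;
\item a closed $G$-invariant set $C_j\subset A^{I_j}$ containing $0$.
\end{itemize}
Let $K_j\subset A^{N_j}$ denote the set of words that equal $w_j$ outside $I_j$ and whose restriction to $I_j$ lies in $C_j$.

Start with $N_1=1$, $I_1=\{0\}$ and $C_1=A$. Given the data of level $j$, choose integers $b_j\ge2$ and $m_j\ge q$ with $m_j/(b_j+m_j)=\alpha_j$, and a word $u_j\in(K_j)^{b_j}$ with the following property:
\begin{equation}\label{eq: dense}
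\text{each point of $K_j\times K_j$ is within $1/j$ of two consecutive factors of $u_j$.}
\end{equation}
This is possible because $b_j$ and $m_j$ can be taken as large as we like. Put
\[ N_{j+1}=(b_j+m_j)N_j,\qquad I_{j+1}=\bigcup_{i=b_j}^{b_j+m_j-1}(iN_j+I_j), \]
\[ C_{j+1}=(C_j)^{m_j}\setminus R_{j+1}(I_{j+1}). \]
The word $w_{j+1}$ consists of the \textbf{prefix} $u_j$ followed by $m_j$ copies of $w_j$. Thus $K_{j+1}\subset\{u_j\}\times(K_j)^{m_j}$. We have $M_j\ge2^{j-1}$ and $M_j/N_j\to\varrho$.

For $l\le j$, the set $I_j$ is a disjoint union of $M_j/M_l$ translates of $I_l$, which we call \textbf{$l$-cells}. Since $R_1(I_1)$ is empty, the construction gives
\begin{equation}\label{eq: cells}
 c\in C_j\iff c|_J\notin R_l(J)\text{ for every }l\le j\text{ and every $l$-cell }J\subset I_j.
\end{equation}
Since $m_j\ge q\ge1/\theta$, Lemma \ref{lemma: deleted} (3) also gives
\begin{equation}\label{eq: padding}
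 c\in C_j\Longrightarrow(0,\dots,0,c)\in C_{j+1}.
\end{equation}

Let $Z=\varprojlim\mathbb Z/N_j\mathbb Z$, with a translation-invariant metric. For $z=(z_j)\in Z$, the \textbf{$j$-blocks} of $z$ are the intervals $[n,n+N_j)$ with $n\equiv z_j \pmod{N_j}$. Define
\[ X=\{(z,x)\in Z\times A^{\mathbb Z}\mid x|_J\in K_j\text{ for every $j$ and every $j$-block $J$ of }z\}. \]
Put $T(z,x)=(z-1,\sigma x)$, where $(\sigma x)_n=x_{n+1}$. We use the metric
\[ d\big((z,x),(z',x')\big)=d(z,z')+\sum_{n\in\mathbb Z}2^{-|n|}\norm{x_n-x'_n}. \]

Call $n\in\mathbb Z$ \textbf{$j$-free} for $z$ if the residue of $n-z_j$ modulo $N_j$ lies in $I_j$. A $(j+1)$-free position is $j$-free. Let $\Free(z)$ be the set of positions that are $j$-free for every $j$. If $n$ is not $j$-free, then the letter $x_n$ is prescribed by $z_j$, and the prescriptions of different levels agree. We will use the following observation repeatedly.
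\begin{itemize}
\item[($*$)] In a given $j$-block, either all $j$-free positions belong to $\Free(z)$ or none do. In the second case the block lies in a prefix of higher level.
\end{itemize}

Let $G$ act on $X$ by applying $g$ to the letters $x_n$ with $n\in\Free(z)$, and fixing $z$ and all other letters. By ($*$) and the invariance of the sets $C_j$, this preserves $X$. The action commutes with $T$. We do not claim that it is continuous, except when $z$ is held fixed.

For each $j$ we define a continuous equivariant map
\[ \psi_j:C_j\to X. \]
Take for $z$ the integer $N_j$. For every $l\ge j$, the interval $[0,N_j)$ is then the last $j$-block of an $l$-block, so $I_j\subset\Free(z)$. Let $\psi_j(c)=(z,x)$, where $x$ equals $c$ on $I_j$, equals $0$ on the rest of $\Free(z)$, and has the prescribed letters elsewhere. This point lies in $X$ by ($*$) and \eqref{eq: padding}. In particular $X$ is nonempty.

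\begin{lemma}\label{lemma: minimal}
The system $(X,T)$ is minimal, and the orbit relation of $G$ is closed in $X\times X$.
\end{lemma}

\begin{proof}
Let $(z,x),(z',x')\in X$, and fix a finite interval. For large $j$ it lies in two consecutive $j$-blocks of $z'$. The sequence $x$ contains $u_j$, aligned with the $j$-blocks of $z$. By \eqref{eq: dense}, some iterate of $(z,x)$ has the same $j$-blocks as $z'$ and is within $1/j$ of $x'$ on these two blocks. This proves minimality.

Next we show that any two positions $n<n'$ of $\Free(z)$ lie in a common block. Take $j$ with $N_j>n'-n$. If they lay in different $(j+1)$-blocks, then $n'$ would be in the prefix of its block, which is impossible.

Now suppose $(z^i,x^i)\to(z,x)$ and $g_i\cdot(z^i,x^i)\to(z,x')$. Passing to a subsequence, we may assume $g_i=g$ for all $i$. If $n\notin\Free(z)$, then $n\notin\Free(z^i)$ for large $i$, so $x'_n=x_n$. If $\Free(z)$ is empty, this gives $x'=x$. Otherwise fix $n_0\in\Free(z)$. After passing to a further subsequence, $n_0$ belongs to $\Free(z^i)$ either for all $i$ or for no $i$. Any other $n\in\Free(z)$ shares a $j$-block with $n_0$ for some $j$, and $z^i_j=z_j$ for large $i$. By ($*$), for large $i$ we have $n\in\Free(z^i)$ if and only if $n_0\in\Free(z^i)$. So $(z,x')$ equals $g\cdot(z,x)$ in the first case and $(z,x)$ in the second.
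\end{proof}

Therefore the orbit space $Y=X/G$ is compact and metrizable, and $T$ induces a minimal homeomorphism $S$ of $Y$. The projection $\pi:(X,T)\to(Y,S)$ is an at most $q$-to-one factor map.

\subsection{Proof of Theorem \ref{theorem: realization}}

It remains to compute the two mean dimensions. Recall that $s=\theta(q-1)\varrho$ and $t=(q-1)\varrho$.

\medskip
\emph{Upper bound for $X$.}
Fix $j$ and $N$. For $(z,x)\in X$, record $z_j$. For each $j$-block meeting $[-N_j,N+N_j)$, record also the image of its $j$-free letters under a $(2/j)$-embedding given by Lemma \ref{lemma: deleted} (2). There are at most $N/N_j+4$ such blocks. We obtain a continuous map to a complex of dimension at most $(N/N_j+4)\,\theta(q-1)M_j$. The $d_N$-diameters of its fibers tend to $0$ as $j\to\infty$, uniformly in $N$. Hence
\[ \mdim(X,T)\le\lim_{j\to\infty}\theta(q-1)\frac{M_j}{N_j}=s. \]

\emph{Lower bound for $X$.}
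Fix $i$ and let $j\ge i$. Choose $\lfloor\theta M_i\rfloor$ positions in each $i$-cell of $I_j$. Consider the words $c\in A^{I_j}$ that vanish at the other positions and satisfy $\norm{c}\le1/i$. They lie in $C_j$ by \eqref{eq: cells}: use the first case of Lemma \ref{lemma: deleted} (3) for $l\le i$, and the second for $l>i$. These words include a cube of side $1/i$ and dimension $(q-1)\lfloor\theta M_i\rfloor M_j/M_i$.

We have $\norm{c-c'}\le d_{N_j}(\psi_j(c),\psi_j(c'))$. For $\varepsilon<1/i$, the width dimension $\widim_\varepsilon$ of this cube equals its dimension \cite[Lemma 3.2]{LW}. Letting $j\to\infty$, we get
\[ \mdim(X,T)\ge(q-1)\varrho\,\frac{\lfloor\theta M_i\rfloor}{M_i}. \]
Letting $i\to\infty$ gives $\mdim(X,T)\ge s$.

\medskip
\emph{Upper bound for $Y$.}
The formula $\pi(z,x)\mapsto(z,(Gx_n)_{n\in\mathbb Z})$ defines an equivariant continuous map $Y\to Z\times(A/G)^{\mathbb Z}$. Each fiber is the quotient of a closed subset of a product of finite sets by a continuous action of $G$. So the map is light.

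The polyhedron $A/G$ has dimension $q-1$. We estimate the image as we estimated $X$, this time recording the $j$-free letters exactly. Its mean dimension is at most $\lim_j(q-1)M_j/N_j=t$. By Lemma \ref{lemma: light}, $\mdim(Y,S)\le t$.

\medskip
\emph{Lower bound for $Y$.}
Fix $i$ and a metric $d$ on $Y$. The map $\pi(z,x)\mapsto Gx_0\in A/G$ is continuous. So there is $\varepsilon>0$ such that
\begin{equation}\label{eq: orbit close}
 d\big(\pi(z,x),\pi(z',x')\big)<\varepsilon\ \Longrightarrow\ \min_{g\in G}\norm{x_0-gx'_0}<\frac1{2qi}.
\end{equation}
For $j\ge i$ let
\[ \Sigma=\{c\in A^{I_j}\mid\norm{c}=1/i\}. \]
Passing to functions modulo constants identifies $\Sigma$ equivariantly with a sphere in $(\mathbb R^G/\mathbb R)^{I_j}$, for the norm $\max_n(\max_hc_n(h)-\min_hc_n(h))$. This representation has dimension $(q-1)M_j$. We will cover $\Sigma$ by elementary sets and count them.

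By Lemma \ref{lemma: deleted} (3), the levels $l\le i$ delete nothing from $\Sigma$. By \eqref{eq: cells} and Lemma \ref{lemma: deleted} (1), the set $\Sigma\setminus C_j$ is therefore covered by at most
\begin{equation}\label{eq: count}
 (q-1)\sum_{i<l\le j}\frac{M_j}{M_l}\le(q-1)M_j\,2^{1-i}
\end{equation}
elementary subsets of $\Sigma$.

Let $m=\widim_\varepsilon(Y,d_{N_j})$. Take an $\varepsilon$-embedding into an $m$-dimensional complex, and pull back the open stars of a fine barycentric subdivision. This covers $Y$ by $m+1$ open sets, each a finite disjoint union of open sets of $d_{N_j}$-diameter less than $\varepsilon$. Let $U$ be a nonempty preimage in $\Sigma\cap C_j$ of one of these small sets under $\pi\circ\psi_j$. It is relatively open and $G$-invariant. We claim that it is elementary.

Pick $c^*\in U$ and $n\in I_j$ with $\max_hc_n^*(h)=1/i$. The $q$ numbers $c^*_n(h)$ range from $0$ to $1/i$, so two consecutive ones differ by more than $1/(qi)$. Let $\lambda$ be their midpoint. By \eqref{eq: orbit close}, applied at time $n$, for each $c\in U$ the letter $c_n$ is at distance less than $1/(2qi)$ from a translate of $c^*_n$. Hence no coordinate of $c_n$ equals $\lambda$, and
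\[ c\longmapsto\{h\in G\mid c_n(h)>\lambda\} \]
is a continuous equivariant map $U\to\mathcal S$. This proves the claim.

Thus $\Sigma\cap C_j$ is covered by $m+1$ elementary sets. By Corollary \ref{corollary: elementary} (2), they extend to elementary subsets of $\Sigma$. Now \eqref{eq: count} and Corollary \ref{corollary: elementary} (3) give
\[ m+1+(q-1)M_j\,2^{1-i}\ge(q-1)M_j. \]
The number $\varepsilon$ does not depend on $j$. Dividing by $N_j$ and letting $j\to\infty$, we obtain $\mdim(Y,S)\ge(1-2^{1-i})\,t$. Since $i$ is arbitrary, $\mdim(Y,S)\ge t$.

\medskip
We have shown that $\mdim(X,T)=s$ and $\mdim(Y,S)=t$. This proves Theorem \ref{theorem: realization}. \qed

\end{document}
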